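\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\Arr}{\textsc{Arrival}}
\newcommand{\new}[1]{{\em #1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\title[Arrival is solvable in polynomial time]{The Arrival problem, and rotor routing on arbitrary directed graphs, are solvable in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zero-player games, rotor routing, mean occupation time, diagonal scaling, nonexpansive maps, multiplicative weights}

\begin{document}

\begin{abstract}
\Arr\ asks whether a train driven by alternating switches ever reaches a given station. G\"artner, Haslebacher and Hoang solved it in subexponential time. We solve it in deterministic polynomial time, which answers a question of Dohrau, G\"artner, Kohler, Matou\v{s}ek and Welzl. The proof starts from the Perron-Frobenius scaling that Akian and Gaubert used for stochastic games. This scaling shows that a coordinatewise median of approximate solutions of the flow equations is again an approximate solution, with a loss that is polynomial however long the journey is. We can then run a multiplicative weights method on an exponentially large set of candidates with a tree structure. The method also gives, in polynomial time and on any directed graph, the complete outcome of rotor routing with exponentially many tokens, and the position of a rotor walk at a time written in binary.
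\end{abstract}

\maketitle

\section{Introduction}
\subparagraph{Motivation and earlier works}
\Arr\ is a game without players. Every vertex of a directed graph has a first and a second successor, and a train which visits a vertex repeatedly is sent to these two successors in turn. Given an origin and a destination, one must decide whether the train reaches the destination. Simulation does not give an efficient answer, since the journey may be exponentially long in the number $n$ of vertices. The journey is a special case of the rotor walk, a deterministic analogue of the random walk~\cite{HLMPPW,HP}.

Dohrau, G\"artner, Kohler, Matou\v{s}ek and Welzl introduced the problem in~\cite{DGKMW}. They placed it in $\mathrm{NP}\cap\mathrm{coNP}$, using as certificates the integer solutions of a system of flow equations, called switching flows, and they asked whether it is solvable in polynomial time. Karthik~\cite{Karthik} put the search for a switching flow in PLS. G\"artner et al.~\cite{GHHKMS} put this search in CLS, and the decision problem in $\mathrm{UP}\cap\mathrm{coUP}$. The best running time that we know of for general graphs is
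\begin{equation}\label{old-bound}
2^{{\mathcal O}(\sqrt n\log n)}\enspace,
\end{equation}
due to G\"artner, Haslebacher and Hoang~\cite{GHH}. Better bounds hold for special graphs. The time is polynomial when there is a feedback vertex set of bounded size~\cite{GHH}, and quasi-polynomial when the treewidth is bounded~\cite{Haslebacher}. On tree-like multigraphs, it is polynomial for one train~\cite{ACD} and quasi-polynomial for many trains~\cite{GHM}.

\Arr\ is often compared with mean payoff and stochastic games, on which there has been major progress in 2026, see for instance~\cite{OpenAI,SF,explicit}. The operators of these games are nonexpansive in the sup-norm. By contrast, Haslebacher~\cite{Haslebacher} showed that \Arr\ is a fixed point problem for the $\ell^1$ norm, and we know of no reduction of it to these games. Fixed points of $\ell^1$ contractions can be approximated with polynomially many queries~\cite{HLSW}, but the time bounds we are aware of are not polynomial in the dimension, see~\cite{CLY2}.

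\subparagraph{Contribution}
We prove that \Arr\ belongs to P (Corollary~\ref{coro-arrival}). The bound~\eqref{old-bound} is replaced by
\begin{equation}\label{new-bound}
{\mathcal O}(n^8\log n)
\end{equation}
iterations, each of polynomial bit complexity. We have not tried to lower the exponent. More generally, for arbitrary periodic rotors and numbers of tokens written in binary, we compute in polynomial time where the tokens end and how many times each vertex is visited (Corollaries~\ref{coro-output} and~\ref{coro-odometer}). This solves the search problem of~\cite{Karthik} as well. We also compute the state of a rotor walk at any prescribed time (Corollary~\ref{coro-time}).

Our starting point is an idea of Akian and Gaubert~\cite{AG}. To analyze policy iteration, they rescale the coordinates by a vector of mean return times, which for a single substochastic matrix $M$ solves $\varphi=\un+M\varphi$. The scaled operator is a sup-norm contraction of rate $1-1/\max_i\varphi_i$. We apply this scaling to the transposed matrix of the random walk that the train imitates. Here $\max_i\varphi_i$ may be exponential, so the rate itself is of no use. However, in the scaled coordinates, the $\ell^1$ residual of the linearized flow equations is equivalent to a weighted sup-norm of the coordinates and of their differences, with constants that do not depend on $\varphi$ (Theorem~\ref{th-norm}). The balls of the latter norm are stable by coordinatewise medians, and their points are well described by integer labellings of a tree.

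We then put weights on these labellings, evaluate the flow equations at the weighted median, and update the weights multiplicatively. The residual at the median is polynomially bounded. On the other hand, whenever the median sends the train to the wrong place, the true solution gains at least one unit in the update. It follows that most medians give the right answer. The tree makes it possible to compute them exactly.

Several ingredients come from earlier work. The $\ell^1$ inequality behind the gain is essentially that of~\cite{Haslebacher}. Holroyd and Propp~\cite{HP} compared the visit counts of rotor walks, divided by an invariant measure, at different vertices, and Theorem~\ref{th-norm} is related to their estimates and to the Eulerian scalings of~\cite{CKPPSV}. Friedrich and Levine~\cite{FL} accelerated rotor simulations by starting from an approximation of the visit counts. The analysis of the weights is the classical one of~\cite{LW,FS}. Querying a weighted median comes from noisy binary search~\cite{Horstein,EKS}, querying a central point of a set of candidate fixed points from~\cite{CLY1,HLSW}, and summing exponentially many weights along a tree from~\cite{HS}.

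Section~\ref{sec-model} recalls rotor routing, and Section~\ref{sec-algo} describes the median iteration. The main statements are gathered in Section~\ref{sec-main}. The remaining sections contain their proofs.

\section{Rotor routing on directed graphs}\label{sec-model}

\subsection{The routing process}\label{sec-process}
A \new{network} has a set $[n]:=\{1,\dots,n\}$ of \new{inner vertices} and a disjoint finite set $D$ of \new{terminals}. Every inner vertex $i$ carries a \new{rotor}, that is a map $\rho_i:\Z\to[n]\cup D$, and initially holds $\sigma_i\in\N:=\{0,1,\dots\}$ tokens. A \new{move} takes a token from some inner vertex $i$ and, if this is the $k$th move made at $i$, puts it on $\rho_i(k)$. Tokens on terminals stay there. The values $\rho_i(k)$ with $k\leq 0$ do not affect the process, and only serve to define our maps on all of $\Z^n$.

For $i\in[n]$ and $j\in[n]\cup D$, we define $h_{ij}:\Z\to\Z$ by
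\[
h_{ij}(0)=0,\qquad h_{ij}(k)-h_{ij}(k-1)=\begin{cases}1&\text{if }\rho_i(k)=j,\\0&\text{otherwise.}\end{cases}
\]
So the first $k$ moves at $i$ send $h_{ij}(k)$ tokens to $j$. The maps $h_{ij}$ are nondecreasing, and $\sum_j h_{ij}(k)=k$ for all $k\in\Z$.

We compare the rotors with a Markov chain, given by rational numbers $P_{ij}\geq0$, for $i\in[n]$ and $j\in[n]\cup D$, with $\sum_jP_{ij}=1$. We make two assumptions.
\begin{itemize}
\item[(A1)] An integer $\Delta\geq1$, the \new{discrepancy bound}, is given such that
\[\sum_{i\in[n]}\ \sup_{k\in\Z}\sum_{j\in[n]\cup D}|h_{ij}(k)-kP_{ij}|\leq\Delta\enspace.\]
\item[(A2)] From every inner vertex, the chain reaches $D$ with positive probability.
\end{itemize}

\subsection{Periodic rotors and the Arrival problem}\label{sec-periodic}
A \new{periodic rotor} is given by an explicit list of $m_i\geq1$ successors of $i$, with repetitions allowed, which is read cyclically. We call $m:=\sum_i m_i$ the number of arcs, and take for $P_{ij}$ the frequency of $j$ in the list of $i$. If $q\in\Z$ and $qm_i\leq k\leq(q+1)m_i$, then $h_{ij}(k)$ and $kP_{ij}$ both lie between $qm_iP_{ij}$ and $(q+1)m_iP_{ij}$. Hence (A1) holds with $\Delta=m$.

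In \Arr, all lists have length $2$, and there is a single token, placed at the origin. We declare terminal the destination and all the vertices from which no path leads to it. Then (A2) holds, and the train reaches the destination if and only if the token ends there. (The answer is immediate if the origin is terminal.)

Assumption (A1) also allows exponentially long periods. For instance, a vertex with two successors, which sends $\lfloor kp\rfloor$ of its first $k$ tokens to one of them, contributes at most $2$ to the sum in (A1), for any rational $p\in[0,1]$.

\subsection{Flow equations}\label{sec-flow}
We define $f:\Z^n\to\Z^n$ and $g:\Z^n\to\Z^D$ by
\[
f(x)_j:=\sigma_j+\sum_{i\in[n]}h_{ij}(x_i)\quad(j\in[n]),\qquad
g(x)_j:=\sum_{i\in[n]}h_{ij}(x_i)\quad(j\in D)\enspace.
\]
After $x_i$ moves at each vertex $i$, the numbers of tokens are given by $f(x)-x$ on the inner vertices, and by $g(x)$ on the terminals. Let $M$ be the $n\times n$ matrix with entries $M_{ji}:=P_{ij}$; note the transposition. Vectors are ordered coordinatewise, and $\un$ is the vector of ones. The next facts are standard, see~\cite{HLMPPW,DGKMW,Haslebacher}.

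\begin{prop}\label{prop-flow}
Under Assumptions {\rm (A1)} and {\rm (A2)}, the following hold for all $x,x'\in\Z^n$.
\begin{enumerate}
\item\label{flow-1} The maps $f$ and $g$ are order preserving, and
\[\sum_{j\in[n]}(f(x)_j-x_j)+\sum_{j\in D}g(x)_j=\sum_{j\in[n]}\sigma_j\enspace.\]
\item\label{flow-2} $\|f(x)-f(x')\|_1+\|g(x)-g(x')\|_1\leq\|x-x'\|_1$.
\item\label{flow-3} $\|f(x)-\sigma-Mx\|_1\leq\Delta$. The matrix $M$ is nonnegative, its column sums are at most $1$, and its spectral radius is less than $1$.
\item\label{flow-4} Every sequence of moves is finite. All maximal sequences make the same number $x^*_i$ of moves at each vertex $i$. We have $f(x^*)=x^*$, and $x^*\leq u$ for all $u\in\N^n$ such that $f(u)\leq u$.
\end{enumerate}
\end{prop}

The vector $x^*$ is the \new{odometer} of the network, and $g(x^*)$ is its \new{output}.

\section{Median iteration algorithm: presentation and preliminary properties}\label{sec-algo}

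\subsection{Assumptions and notations}
Only a few properties of rotors will matter. We consider any maps $f:\Z^n\to\Z^n$ and $g:\Z^n\to\Z^D$ such that:
\begin{itemize}
\item[(B1)] $\|f(x)-f(x')\|_1+\|g(x)-g(x')\|_1\leq\|x-x'\|_1$ for all $x,x'\in\Z^n$;
\item[(B2)] $f$ has a fixed point $x^*$.
\end{itemize}
By (B1), the vector $g(x^*)$ is the same for all fixed points. It is the vector that we wish to compute.

Let $S$ be a finite set with positive weights $w(s)$, $s\in S$. The \new{median} $\med_w(a)$ of a function $a:S\to\R$ is the least number $\alpha$ such that $\{s\mid a(s)\leq\alpha\}$ carries at least half of the total weight. For a vector valued function, the median is taken coordinatewise.

\begin{lemma}\label{lem-median}
Let $a,a':S\to\R$.
\begin{enumerate}
\item\label{med-1} If $\psi:\R\to\R$ is nondecreasing, then $\med_w(\psi\circ a)=\psi(\med_w(a))$.
\item\label{med-2} If $|a(s)-a'(s)|\leq r$ for all $s$, then $|\med_w(a)-\med_w(a')|\leq r$.
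\item\label{med-3} The function $\alpha\mapsto\sum_sw(s)|\alpha-a(s)|$ is minimal at $\med_w(a)$.
\end{enumerate}
\end{lemma}

\subsection{The algorithm}
The elements $s$ of $S$ will index candidates $z(s)$ for the fixed point. Given a point $x$, we increase the weights of the candidates that are closer to $f(x)$ than to $x$, and decrease the weights of those that are farther.

\begin{algo}[Median iteration]\label{algo}
\

\noindent\emph{Input}: The maps $f$ and $g$, a finite set $S$, a map $z:S\to\Z^n$, and positive integers $B$ and $N$.

\noindent\emph{Output}: A vector of $\Z^D$.
\begin{enumerate}
\item Put $K:=4B^2+1$, $\lambda:=(K-1)/K$, $T:=4KN+1$, and $w_0\equiv1$.
\item For $t=0,\dots,T-1$, compute $x^t:=\med_{w_t}(z)$, $f(x^t)$ and $g(x^t)$, and define the next weights by
\[
w_{t+1}(s):=w_t(s)\,\lambda^{\ell_t(s)},\qquad
\ell_t(s):=\|f(x^t)-z(s)\|_1-\|x^t-z(s)\|_1\enspace.
\]
\item Return a most frequent vector among $g(x^0),\dots,g(x^{T-1})$.
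\end{enumerate}
\end{algo}

\begin{prop}\label{prop-majority}
Assume {\rm (B1)} and {\rm (B2)}. Assume also that $x^*\in z(S)$, that $\ln|S|\leq N$, and that $\|f(x^t)-x^t\|_1\leq B$ for all $t$. Then
\[\sum_{t=0}^{T-1}\|g(x^t)-g(x^*)\|_1<\frac T2\enspace.\]
In particular, Algorithm~\ref{algo} returns $g(x^*)$.
\end{prop}

The number of iterations is logarithmic in $|S|$ but quadratic in $B$. If the candidates were all the points of an exponentially large box, the medians would be easy to compute, but we would have no polynomial bound $B$. We need a set of candidates whose medians are easy to compute and have a small residual.

\section{Bounds on the number and on the cost of median iterations}\label{sec-main}

In Sections~\ref{sec-scaling} and~\ref{sec-tree}, we keep Assumptions (B1) and (B2), and add:
\begin{itemize}
\item[(B3)] we are given an integer $\Delta\geq1$, a vector $\sigma\in\Q^n$, and a nonnegative matrix $M\in\Q^{n\times n}$, with column sums at most $1$ and spectral radius less than $1$, such that $\|f(x)-\sigma-Mx\|_1\leq\Delta$ for all $x\in\Z^n$.
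\end{itemize}
We denote by $m_1$ the sum of $n$ and of the number of nonzero entries of $M$.

\subsection{Scaling by mean occupation times}\label{sec-scaling}
The matrix $(I-M)^{-1}=\sum_{k\geq0}M^k$ is nonnegative. We define $\bar x$ and $\varphi$ by
\begin{equation}\label{def-phi}
\bar x=\sigma+M\bar x,\qquad\varphi=\un+M\varphi\enspace,
\end{equation}
so that $\varphi\geq\un$. For a network, start one random walk from each inner vertex. Then $\varphi_j$ is the mean total number of visits to $j$, and
\[c_{ij}:=M_{ji}\varphi_i\]
is the mean total number of steps from $i$ to $j$.

Writing $\varphi y$ for the coordinatewise product, we use the change of variables $x=\bar x+\varphi y$. As in~\cite{AG}, it turns $x\mapsto\sigma+Mx$ into a sup-norm contraction. The scaled version of $f$ itself need not be nonexpansive in the sup-norm. We use instead the norm
\[
\|y\|_\varphi:=\max\Big(\max_{i\in[n]}|y_i|,\ \max_{i,j\in[n]}c_{ij}|y_i-y_j|\Big)\enspace.
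\]

\begin{theorem}\label{th-norm}
For all $y\in\R^n$, we have
\[\|y\|_\varphi\leq\|(I-M)(\varphi y)\|_1\leq m_1\|y\|_\varphi\enspace.\]
\end{theorem}

By Lemma~\ref{lem-median}, the balls of $\|\cdot\|_\varphi$ are stable by medians. So, if all the points $x$ of a family satisfy $\|\sigma+Mx-x\|_1\leq r$, then their median satisfies the same inequality with $m_1r$ instead of $r$. This does not depend on the size of the family or on the spectral radius of $M$.

\subsection{Candidates indexed by the labellings of a tree}\label{sec-tree}
Let $J\geq1$ be the least integer such that $2^J>\max_i\varphi_i$. We define partitions $\Pi_0,\dots,\Pi_J$ of $[n]$. The partition $\Pi_0$ has a single class. For $l\geq1$, the classes of $\Pi_l$ are the connected components of the undirected graph in which $i$ and $j$ are adjacent when $\max(c_{ij},c_{ji})\geq2^l$. Each partition refines the previous one. Since $c_{ij}\leq\varphi_i<2^J$, the classes of $\Pi_J$ are singletons.

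The pairs $(l,C)$ with $C\in\Pi_l$ are the nodes of a tree, in which the parent of $(l,C)$ is the node $(l-1,C')$ such that $C\subset C'$. The root is $(0,[n])$ and the leaves are the nodes $(J,\{i\})$. Put $R:=2n\Delta$. Let $S$ be the set of labellings $s$ of the nodes by integers such that $s(0,[n])=0$ and
\begin{equation}\label{def-S}
|s(l,C)-2s(l-1,C')|\leq R\quad\text{whenever $(l-1,C')$ is the parent of $(l,C)$.}
\end{equation}
To a labelling we associate the vectors with coordinates
\begin{equation}\label{def-z}
y(s)_i:=2^{-J}s(J,\{i\}),\qquad z(s)_i:=\lceil\bar x_i+\varphi_i\,y(s)_i\rceil\enspace.
\end{equation}
Thus $y(s)_i$ is written in base $2$ with digits between $-R$ and $R$, and two coordinates share their digits as long as they belong to the same class. We finally set
\begin{equation}\label{def-BN}
B:=\Delta+2n+4m_1R,\qquad N:=nJ\lceil\log_2(2R+1)\rceil\enspace.
\end{equation}
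The tree has at most $nJ$ nodes besides the root, so $\ln|S|\leq N$.

\begin{prop}\label{prop-candidates}
With these definitions:
\begin{enumerate}
\item\label{cand-1} every fixed point of $f$ belongs to $z(S)$;
\item\label{cand-2} for all positive weights $w$ on $S$, the point $x=\med_w(z)$ satisfies $\|f(x)-x\|_1\leq B$.
\end{enumerate}
\end{prop}

Let $L\geq n$ be the bit size of $(M,\sigma)$. By Cramer's rule, $J$ and the sizes of $\bar x$ and $\varphi$ are polynomial in $L$.

\begin{prop}\label{prop-compute}
When Algorithm~\ref{algo} is applied to the data~\eqref{def-S}--\eqref{def-BN}, every point $x^t$ can be computed exactly from the points $x^\tau$ and $f(x^\tau)$, $\tau<t$, with a number of bit operations that is polynomial in $L$ and $\Delta$.
\end{prop}

Propositions~\ref{prop-majority}, \ref{prop-candidates} and~\ref{prop-compute} together give our main result.

\begin{theorem}\label{th-main}
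Under Assumptions {\rm (B1)--(B3)}, Algorithm~\ref{algo}, applied to the data~\eqref{def-S}--\eqref{def-BN}, returns $g(x^*)$ after
\[T={\mathcal O}\big(m_1^2\,n^3\Delta^2J\log(2n\Delta)\big)\]
iterations. If $f$ and $g$ can be evaluated in polynomial time, then the whole computation takes a time polynomial in $\Delta$ and in the size of the input.
\end{theorem}

\subsection{Consequences for rotor routing}\label{sec-consequences}
By Proposition~\ref{prop-flow}, Assumptions (A1) and (A2) imply (B1)--(B3). In the next two statements, we consider networks satisfying (A1) and (A2), whose maps $h_{ij}$ can be evaluated in polynomial time. The numbers $\sigma_i$ and $P_{ij}$ are written in binary.

\begin{coro}\label{coro-output}
The output of a network can be computed in a time polynomial in $\Delta$ and in the size of the input. For periodic rotors, this time is polynomial in the size of the input.
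\end{coro}

\begin{coro}\label{coro-odometer}
The same bounds hold for the computation of the odometer, and so, for periodic rotors, of their final positions.
\end{coro}

\begin{coro}\label{coro-arrival}
\Arr\ is solvable in deterministic polynomial time. On a graph with $n$ vertices, ${\mathcal O}(n^8\log n)$ median iterations are enough.
\end{coro}

The \new{rotor walk} is the trajectory of a single token on a directed graph in which every vertex carries a periodic rotor. There are no terminals, and we do not assume any connectivity.

\begin{coro}\label{coro-time}
Given the rotors, the origin, and an integer $\theta\geq0$ written in binary, one can compute in polynomial time the position of the rotor walk after $\theta$ moves, and the number of these moves made at each vertex.
\end{coro}

The bound of Theorem~\ref{th-main} is polynomial in $\Delta$ and not in $\log\Delta$. It therefore does not cover rotors that repeat a successor a number of times written in binary, nor general $\ell^1$ contractions.

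\section{Proof of the preliminary results of Sections~\ref{sec-model} and~\ref{sec-algo}}

\begin{proof}[Proof of Proposition~\ref{prop-flow}]
Point~\ref{flow-1} holds because the $h_{ij}$ are nondecreasing and $\sum_jh_{ij}(k)=k$. The same two properties give $\sum_j|h_{ij}(x_i)-h_{ij}(x'_i)|=|x_i-x'_i|$, where $j$ ranges over $[n]\cup D$. Summing over $i$ and using the triangle inequality, we get Point~\ref{flow-2}. In Point~\ref{flow-3}, the inequality follows from (A1), and the bound on the spectral radius from (A2).

Let $x$ count the moves of a finite sequence. The numbers of tokens are nonnegative, so $x\leq f(x)\leq\sigma+Mx+\Delta\un$. Since $(I-M)^{-1}$ is nonnegative, we get, with the notation~\eqref{def-phi},
\begin{equation}\label{bound-odometer}
0\leq x\leq\bar x+\Delta\varphi\enspace.
\end{equation}
Hence every sequence is finite, and a maximal one ends with $f(x)=x$. Now let $u\in\N^n$ satisfy $f(u)\leq u$. If $x\leq u$ and $x_i=u_i$, then $f(x)_i\leq f(u)_i\leq x_i$, so that there is no token on $i$. It follows that the inequality $x\leq u$ is preserved by every move. Applying this to the counts of two maximal sequences shows that they coincide.
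\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-median}]
Let $\alpha=\med_w(a)$. The set $\{a\leq\alpha\}$ carries at least half of the weight, and $\{a<\alpha\}$ less than half. The first set is contained in $\{\psi\circ a\leq\psi(\alpha)\}$, and the second one contains $\{\psi\circ a<\psi(\alpha)\}$. This gives Point~\ref{med-1}. The median is order preserving in $a$ and commutes with the addition of constants, which gives Point~\ref{med-2}. Finally, the convex function of Point~\ref{med-3} has a negative left derivative and a nonnegative right derivative at $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-majority}]
Put $\eta:=-\ln\lambda$, so that $1/K\leq\eta\leq1/(K-1)=1/(4B^2)$, and let $W_t:=\sum_sw_t(s)$. The triangle inequality gives $|\ell_t(s)|\leq\|f(x^t)-x^t\|_1\leq B$. Point~\ref{med-3} of Lemma~\ref{lem-median}, applied to each coordinate, gives $\sum_sw_t(s)\ell_t(s)\geq0$. Since $e^{-a}\leq1-a+a^2$ for $|a|\leq1$, we obtain
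\[
W_{t+1}\leq\sum_sw_t(s)\big(1-\eta\ell_t(s)+\eta^2B^2\big)\leq(1+\eta^2B^2)W_t\enspace.
\]
Therefore $\ln W_T\leq N+T\eta^2B^2$.

Choose $s^*$ such that $z(s^*)=x^*$. As $x^*=f(x^*)$, Assumption (B1) yields
\[
\ell_t(s^*)=\|f(x^t)-f(x^*)\|_1-\|x^t-x^*\|_1\leq-\|g(x^t)-g(x^*)\|_1\enspace.
\]
From $w_T(s^*)\leq W_T$, we deduce that
\[
\sum_{t=0}^{T-1}\|g(x^t)-g(x^*)\|_1\leq\frac N\eta+T\eta B^2\leq KN+\frac T4<\frac T2\enspace.
\]
Since $g$ takes integer values, more than half of the terms on the left vanish.
\end{proof}

\section{Proof of Theorem~\ref{th-norm}}
Let $b:=(I-M)(\varphi y)$. Equation~\eqref{def-phi} reads $\varphi_j=1+\sum_ic_{ij}$, and so
\[
b_j=\varphi_jy_j-\sum_ic_{ij}y_i=y_j+\sum_ic_{ij}(y_j-y_i)\enspace.
\]
Taking absolute values and summing over $j$, we get $\|b\|_1\leq m_1\|y\|_\varphi$.

We turn to the other inequality. As $(I-M)^{-1}$ is nonnegative and maps $\un$ to $\varphi$, we have $|\varphi_iy_i|\leq\|b\|_\infty\varphi_i$. Hence $|y_i|\leq\|b\|_1$ for all $i$.

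Now fix $j\in[n]$. Changing $y$ into $-y$ if necessary, we may assume that $y_j\geq0$. The vector $u:=\varphi y-y_j\varphi$ satisfies $u_j=0$ and, by~\eqref{def-phi},
\begin{equation}\label{eq-u}
u=Mu+b-y_j\un\enspace.
\end{equation}
We write $u=u^+-u^-$ for its decomposition in positive and negative parts, and similarly for $b$. Equation~\eqref{eq-u} implies $u^+\leq Mu^++b^+$. We sum this inequality over the coordinates $k\neq j$. Since $u^+_j=0$ and the column sums of $M$ are at most $1$, we find
\[
\|u^+\|_1\leq\|u^+\|_1-(Mu^+)_j+\sum_{k\neq j}b_k^+\enspace.
\]
Thus $(Mu^+)_j\leq\sum_{k\neq j}b_k^+\leq\|b\|_1$. The $j$th coordinate of~\eqref{eq-u} then gives
\[
(Mu^-)_j=(Mu^+)_j+b_j-y_j\leq\sum_kb_k^+\leq\|b\|_1\enspace.
\]
For every $i$, the number $c_{ij}|y_i-y_j|=M_{ji}|u_i|$ is at most $(Mu^+)_j$ or $(Mu^-)_j$, according to the sign of $u_i$. It is therefore at most $\|b\|_1$.\qed

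\section{Step functions and the results of Section~\ref{sec-tree}}

\begin{proof}[Proof of Proposition~\ref{prop-candidates}]
Let $x^*$ be a fixed point of $f$, and write $x^*=\bar x+\varphi y^*$. Then $(I-M)(\varphi y^*)=f(x^*)-\sigma-Mx^*$, so that $\|y^*\|_\varphi\leq\Delta$ by (B3) and Theorem~\ref{th-norm}. If $l\geq1$, two elements $i,j$ of a class of $\Pi_l$ are joined by a path of at most $n-1$ edges in the graph defining $\Pi_l$. Along each edge, $y^*$ varies by at most $2^{-l}\Delta$. Hence
\begin{equation}\label{osc}
|y^*_i-y^*_j|\leq(n-1)2^{-l}\Delta\enspace.
\end{equation}
Define $s(0,[n]):=0$ and $s(l,C):=\lfloor2^ly^*_{\min C}\rfloor$ for $l\geq1$. Condition~\eqref{def-S} holds for $l=1$, since $|s(1,C)|\leq2\Delta\leq R$. For $l\geq2$, we apply~\eqref{osc} to the elements $\min C$ and $\min C'$ of the class $C'\in\Pi_{l-1}$, and get
\[
|s(l,C)-2s(l-1,C')|\leq2(n-1)\Delta+2\leq R\enspace.
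\]
So $s\in S$. Moreover $0\leq y^*_i-y(s)_i<2^{-J}<1/\varphi_i$, which means that $x^*_i-1<\bar x_i+\varphi_iy(s)_i\leq x^*_i$. Thus $z(s)=x^*$, and Point~\ref{cand-1} is proved.

Consider now any $s\in S$. If $i\in C\in\Pi_l$, we divide~\eqref{def-S} by the appropriate power of $2$ and sum along the path from $(l,C)$ to the leaf $(J,\{i\})$. This gives
\begin{equation}\label{tail}
|y(s)_i-2^{-l}s(l,C)|\leq2^{-l}R\enspace.
\end{equation}
For $l=0$, we get $|y(s)_i|\leq R$. For $i\neq j$, let $l<J$ be the largest index such that $i$ and $j$ are in the same class of $\Pi_l$. Then $c_{ij}<2^{l+1}$, and $|y(s)_i-y(s)_j|\leq2^{1-l}R$ by~\eqref{tail}. Hence $\|y(s)\|_\varphi\leq4R$ for all $s\in S$.

Let $\hat y:=\med_w(y)$. By Point~\ref{med-2} of Lemma~\ref{lem-median}, $\|\hat y\|_\varphi\leq4R$. By Point~\ref{med-1} of the same lemma, $x=\med_w(z)$ is equal to $\lceil\bar x+\varphi\hat y\rceil$, so $x=\bar x+\varphi\hat y+\varepsilon$ with $\varepsilon\in[0,1)^n$. We have
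\[
f(x)-x=(f(x)-\sigma-Mx)-(I-M)(\varphi\hat y)-(I-M)\varepsilon\enspace.
\]
The $\ell^1$ norms of the three terms are at most $\Delta$, $4m_1R$ (by Theorem~\ref{th-norm}), and $2n$. This proves Point~\ref{cand-2}.
\end{proof}

The labels range over exponentially large intervals, so the usual dynamic programming on a tree cannot be applied as it stands. We show that the functions it produces change value at few places. An integer $k$ is a \new{jump} of $U:\Z\to\Q$ if $U(k)\neq U(k+1)$. When a finite set $E$ contains all the jumps of $U$, we store $U$ as the table of its values on the $|E|+1$ intervals that $E$ delimits.

\begin{lemma}\label{lem-sum}
Let $\omega_1,\dots,\omega_n:\Z\to\Q$ be given by tables, with all their jumps in a finite set $E$. Then
\[
Z(\omega):=\sum_{s\in S}\ \prod_{i\in[n]}\omega_i\big(s(J,\{i\})\big)
\]
can be computed with ${\mathcal O}(nJR^2(|E|+1))$ arithmetic operations and table look-ups.
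\end{lemma}

\begin{proof}
We define $U_{J,\{i\}}:=\omega_i$ and, for $l<J$,
\begin{equation}\label{recursion}
U_{l,C}(k):=\prod_{C''}\ \sum_{d=-R}^RU_{l+1,C''}(2k+d)\enspace,
\end{equation}
where the product is over the children $(l+1,C'')$ of $(l,C)$. By induction, $U_{l,C}(k)$ is the sum of $\prod_{i\in C}\omega_i(s(J,\{i\}))$ over the labellings $s$ of the subtree rooted at $(l,C)$ that satisfy~\eqref{def-S} and give the label $k$ to its root. In particular, $Z(\omega)=U_{0,[n]}(0)$.

We claim that the jumps of $U_{l,C}$ belong to
\[
E_l:=\{k\in\Z\mid|k-2^{l-J}\kappa|\leq R+1\text{ for some }\kappa\in E\}\enspace.
\]
This is clear for $l=J$. Let $l<J$, and let $k$ be a jump of $U_{l,C}$. For some child and some $d$, we have $U_{l+1,C''}(2k+d)\neq U_{l+1,C''}(2k+d+2)$. So $U_{l+1,C''}$ has a jump $k'$ with $|k'-2k|\leq R+1$. By induction, $|k'-2^{l+1-J}\kappa|\leq R+1$ for some $\kappa\in E$. Adding these two inequalities and dividing by $2$ proves the claim.

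We have $|E_l|\leq(2R+3)|E|$. Going from the leaves to the root, we evaluate~\eqref{recursion} at one point of each interval delimited by $E_l$. Every edge of the tree costs ${\mathcal O}(R(|E_l|+1))$ operations, and there are at most $nJ$ edges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-compute}]
Put $\zeta_i(k):=\lceil\bar x_i+2^{-J}\varphi_ik\rceil$, which is nondecreasing in $k$. Since the $\ell^1$ norm is a sum over the coordinates, we have $w_t(s)=\prod_i\omega_i(s(J,\{i\}))$, with
\[
\omega_i(k):=\prod_{\tau<t}\lambda^{|f(x^\tau)_i-\zeta_i(k)|-|x^\tau_i-\zeta_i(k)|}\enspace.
\]
Let $k$ be a jump of $\omega_i$. There exist $\tau<t$ and an integer $a$, with $\zeta_i(k)\leq a<\zeta_i(k+1)$, which is a jump of the function $a\mapsto|f(x^\tau)_i-a|-|x^\tau_i-a|$. The latter condition means that
\[\min(x^\tau_i,f(x^\tau)_i)\leq a<\max(x^\tau_i,f(x^\tau)_i)\enspace,\]
and the former means that $k=\lfloor2^J(a-\bar x_i)/\varphi_i\rfloor$. We can thus list a set $E$ containing the jumps of all the $\omega_i$. By Proposition~\ref{prop-candidates},
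\[|E|\leq\sum_{\tau<t}\|f(x^\tau)-x^\tau\|_1\leq BT\enspace.\]

Lemma~\ref{lem-sum} gives the total weight of $S$. If we multiply $\omega_i$ by the indicator function of $\{k\leq\kappa\}$, which adds at most one jump, it gives the weight of the set $\{s\mid s(J,\{i\})\leq\kappa\}$. The leaf labels lie in $[-2^JR,2^JR]$, by~\eqref{tail}. So a bisection on $\kappa$, with ${\mathcal O}(J+\log R)$ steps, finds the median $\kappa_i$ of $s(J,\{i\})$. By Lemma~\ref{lem-median}, $x^t_i=\zeta_i(\kappa_i)$.

It remains to bound the size of the numbers. The quantities $J$, $R$, $B$, $N$ and $T$ are polynomial in $L$ and $\Delta$. So are the sizes of the points $x^\tau$, since $|x^\tau_i-\bar x_i|\leq R\varphi_i+1$, and those of the points $f(x^\tau)$ and of the elements of $E$ and $E_l$. Every value of a table, and every partial sum or product in~\eqref{recursion}, is a sum of at most $|S|$ terms of the form $\lambda^a$, where $a$ is an integer and $|a|\leq BT$. Such a number becomes an integer when it is multiplied by $(K(K-1))^{BT}$, and so it has ${\mathcal O}(N+BT\log K)$ bits.
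\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Proposition~\ref{prop-candidates} provides the assumptions of Proposition~\ref{prop-majority}, so the algorithm returns $g(x^*)$. We have $T={\mathcal O}(B^2N)$, with $B={\mathcal O}(m_1n\Delta)$ and $N={\mathcal O}(nJ\log(2n\Delta))$. The vectors $\bar x$ and $\varphi$ are obtained by solving two linear systems, and the tree by computing connected components. The cost of the iterations is bounded by Proposition~\ref{prop-compute}.
\end{proof}

\section{The results of Section~\ref{sec-consequences}}

Corollary~\ref{coro-output} is the special case of Theorem~\ref{th-main} given by Proposition~\ref{prop-flow}, since $\Delta=m$ for periodic rotors.

\begin{proof}[Proof of Corollary~\ref{coro-odometer}]
We use a bisection on one coordinate, in the spirit of~\cite{GHH}. Fix $v\in[n]$ and $k\in\N$. Consider the network in which $v$ is made terminal, and in which every other inner vertex $j$ starts with $\sigma_j+h_{vj}(k)$ tokens. It satisfies (A1) and (A2) with the same $\Delta$. Let $u^k\in\N^n$ be its odometer, completed by $u^k_v:=k$. Then $f(u^k)_j=u^k_j$ for $j\neq v$. Put
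\[a(k):=f(u^k)_v-k\enspace.\]
The number $f(u^k)_v$ is the sum of $\sigma_v+h_{vv}(k)$ and of the output of the new network at $v$. So $a(k)$ can be computed by Corollary~\ref{coro-output}.

We claim that $a(k)\leq0$ if and only if $k\geq x^*_v$. If $a(k)\leq0$, then $f(u^k)\leq u^k$. Point~\ref{flow-4} of Proposition~\ref{prop-flow} gives $x^*\leq u^k$, and so $x^*_v\leq k$. Conversely, the same point, applied to the new networks, shows that $u^k$ is nondecreasing in $k$, and that $u^k\leq x^*$ when $k=x^*_v$. The last inequality gives $a(x^*_v)\leq f(x^*)_v-x^*_v=0$. Moreover, by Point~\ref{flow-1}, $a(k)=\sum_j\sigma_j-\sum_{j\in D}g(u^k)_j$, which is nonincreasing in $k$. This proves the claim.

By~\eqref{bound-odometer}, $x^*_v\leq\bar x_v+\Delta\varphi_v$. Hence a bisection with polynomially many steps finds $x^*_v$. For a periodic rotor, the final position is $x^*_v$ modulo $m_v$.
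\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro-arrival}]
We apply Theorem~\ref{th-main} to the network of Section~\ref{sec-periodic}, for which $\Delta=2n$ and $m_1\leq3n$. From any vertex, the random walk reaches $D$ within $n$ steps with probability at least $2^{-n}$. Its mean duration is thus at most $n2^n$. Hence $\varphi_i\leq n^22^n$ and $J={\mathcal O}(n)$, which gives~\eqref{new-bound}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro-time}]
For a vertex $v$ and $k\in\N$, let $t_v(k)$ be the number of moves made before the $(k+1)$th visit to $v$, or $+\infty$ if there is no such visit. Consider the network whose terminals are $v$ and the vertices from which no path leads to $v$. It satisfies (A2). Place one token at the origin, and one token at each of the vertices $\rho_v(1),\dots,\rho_v(k)$, so that $j$ receives $h_{vj}(k)$ of the latter.

By Proposition~\ref{prop-flow}, we may route these $k+1$ tokens one after the other, in this order, each until it is on a terminal. As long as the previous tokens have ended at $v$, the current one follows the next part of the rotor walk. If a token ends at another terminal, then the walk never visits $v$ again. So $t_v(k)$ is finite if and only if all the tokens end at $v$. In this case, $t_v(k)$ is the sum of $k$ and of the coordinates of the odometer, and these numbers count the moves made at each vertex up to that time. They can be computed in polynomial time by Corollaries~\ref{coro-output} and~\ref{coro-odometer}.

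The function $t_v$ is nondecreasing, and $t_v(k)\geq k$. For each $v$, a bisection on $k\in[0,\theta]$ therefore decides whether $t_v(k)=\theta$ for some $k$. This happens for exactly one vertex, which is the position of the walk after $\theta$ moves.
\end{proof}

\end{document}
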